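# Closed minimal surfaces in every codimension: existence, density and equidistribution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed Riemannian manifold of dimension at least three contains at least two closed branched minimal surfaces. For a generic metric there are infinitely many, their union is dense, and a sequence of them is equidistributed. The main step shows that the Gromov–Guth widths of two-dimensional cycles are approximated by min-max values of the viscosity method.

## 1. Introduction

Let $M$ be a closed connected manifold of dimension $n\ge3$. A *minimal surface* in $(M,g)$ will mean the image $\Sigma$ of a nonconstant weakly conformal harmonic map from a closed connected Riemann surface. Such a map is a smooth minimal immersion away from finitely many branch points. We count images, so multiple covers do not give new surfaces.

**Previous results.** For $n=3$, a minimal surface exists by Almgren and Pitts [Al, Pt]. Yau's conjecture that there are infinitely many was proved by Marques–Neves [MN] and Song [So]. Generic density and equidistribution are due to Irie–Marques–Neves [IMN] and Marques–Neves–Song [MNS]. All of these rely on the regularity theory of hypersurfaces. In higher codimension, Almgren's min-max varifolds are not known to be branched minimal surfaces.

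For $n\ge4$, Sacks and Uhlenbeck [SU] found minimal spheres when some $\pi_k(M)$, $k\geq2$, is nonzero. Incompressible surfaces were treated in [SY, SU]. Min-max theories in higher genus were developed by Zhou [Zh] and, through the viscosity method, by Rivière, Pigati and Michelat [Ri, PR1, PR2, Pi, Mi]. They require a nontrivial family of maps from a fixed surface, and different families may produce covers of the same surface. Pigati and Rivière [PR2, §1] asked how to adapt Gromov's volume spectrum to this setting.

In 2026, Cheng and Zhou [CZ] used multisections to prove that one minimal surface exists when $n=4$ or $5$, and more generally when $M$ is oriented and $H_4(M;\mathbb Z)$ or $H_5(M;\mathbb Z)$ is nonzero. To my knowledge, existence in a general manifold of dimension $n\ge6$ was open, as was generic infinitude in a general manifold of any dimension $n\ge4$.

**Theorem A.** *Every closed Riemannian manifold of dimension $n\ge3$ contains at least two minimal surfaces. If it contains only finitely many, then two of them have an irrational ratio of areas.*

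**Theorem B.** *For a residual set of smooth metrics $g$ on $M$:*

1. *the union of the minimal surfaces of $(M,g)$ is dense, so there are infinitely many;*
2. *there is a sequence of minimal surfaces $\Sigma_i$, with repetitions allowed, such that for all $f\in C^0(M)$*
$$\lim_{k\to\infty}\frac{\sum_{i\le k}\int_{\Sigma_i}f\,d\mathcal H^2}{\sum_{i\le k}\mathcal H^2(\Sigma_i)}=\frac1{\operatorname{Vol}(M,g)}\int_Mf\,d\mathrm{vol}_g .$$

*The same holds for a residual subset of every conformal class.*

Combining this with the generic regularity theorems of Moore [Mo1, Theorem 5.1.1; Mo2] and White [Wh2], for a generic metric these surfaces are immersed if $n\ge4$ and embedded if $n\ge5$.

Let $\omega_p(g)$ be the $p$-width of mod 2 two-dimensional cycles, recalled in §2.3.

**Theorem C.** *For every $g$ and $p$, the number $2\omega_p(g)$ is a limit of finite sums of areas of minimal surfaces in $(M,g)$.*

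The factor 2 comes from orientation covers. Theorem B(2) uses the Weyl law from Wu's recent preprint [Wu]; Theorems A, B(1) and C do not. We do not prove infinitude for every metric.

**Method.** We use families of maps defined on the fibres of a piecewise linear map in general position. These fibres change topology, but they are singular only at isolated points. A point can be held fixed during a deformation at no cost in area. This lets us apply the fixed-domain theory over one simplex of the parameter space at a time (§§3–4). We then show that every sweepout by cycles is approximated by such a family, with almost no loss of area (§5). The applications are in §§6–7.

## 2. Results used

We embed $(M,g)$ isometrically in $\mathbb R^N$ and write $\Pi$ for the nearest-point projection of a tubular neighbourhood. The area of a map $u$ from a surface, counted with multiplicity, is $A(u)$.

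### 2.1. Minimal surfaces

For a map $u$ parametrizing a minimal surface $\Sigma$, let $\mu_u$ be the push-forward of its area measure. Let $\mathcal M_\gamma(g)$ be the set of finite, possibly empty, sums of measures $\mu_u$ whose domains have genus at most $\gamma$. Put
$$\Lambda_\gamma(g)=\{\tfrac12\mu(M):\mu\in\mathcal M_\gamma(g)\}.$$

**(M1)** By unique continuation, $\mu_u$ is a positive integer multiple of $\mathcal H^2\llcorner\Sigma$; see [GOR].

**(M2)** By the monotonicity formula, $\mu_u(B_r(y))\ge cr^2$ for $y\in\Sigma$ and $r\le r_0$. The constants depend only on bounds for the curvature and injectivity radius.

**(M3)** If $g_j\to g$ smoothly and the measures $\mu_j\in\mathcal M_\gamma(g_j)$ have bounded mass, then a subsequence converges weakly to an element of $\mathcal M_\gamma(g)$. In particular, $\Lambda_\gamma(g)$ is closed.

For a fixed metric, (M3) is bubble-tree compactness, with no loss of energy because the maps are conformal [Pa, CT, Zhu]. The number of components is bounded by (M2). Varying metrics reduce to this case: along a rapidly converging subsequence, the $(M,g_j)$ are totally geodesic slices of one smooth metric on $M\times S^1$, converging to a slice $(M,g)$.

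### 2.2. The viscosity method

Let $S$ be a closed surface and $M'$ a closed Riemannian manifold. Let $\mathfrak M$ be the manifold of $W^{2,4}$ immersions $\Psi:S\to M'$. Give it the Finsler norm $\|w\|_\infty+\|\nabla w\|_\infty+\|\nabla^2w\|_{L^4}$, computed in the induced metric. Put
$$G(\Psi)=\int_S|\mathrm{II}^\Psi|^4\,d\mathrm{vol}_\Psi,\qquad A_s=A+sG .$$

**(V1)** The manifold $\mathfrak M$ is complete, $A$ and $G$ are $C^1$, and $\|dG\|$ is bounded on sets where $A+G$ is bounded [Pi, Proposition 2.1 and proof of Proposition 2.5]. Orientability is not needed here.

**(V2)** Suppose $S$ is connected and oriented, of genus at most $\gamma$. Let $s_k\to0$, and let $\Psi_k$ be smooth immersions of bounded area with
$$\|dA_{s_k}(\Psi_k)\|<s_k^{5/4},\qquad s_k\log(1/s_k)\,G(\Psi_k)\to0 .$$
Then, along a subsequence, their area measures converge to an element of $\mathcal M_\gamma(M')$.

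This is the theorem of Rivière and Pigati–Rivière [Ri, PR1], in the form [Pi, Theorems 1.1 and 1.4], where $s=\sigma^4$.

### 2.3. Widths

All chains and cohomology have coefficients in $\mathbb Z_2$. We write $\mathbf M$ for mass. Let $\mathcal Z(M)$ be the path component of zero in the space of finite-mass 2-cycles, with the flat topology.

The space $\mathcal Z(S^n)$ is a $K(\mathbb Z_2,n-2)$. Pull back its fundamental class by a degree-one map $M\to S^n$ that is constant outside a ball. The resulting class $\lambda\in H^{n-2}(\mathcal Z(M))$ is independent of the ball.

A *$p$-sweepout* is a continuous map $\Phi:X\to\mathcal Z(M)$ from a finite cubical complex $X\subset\mathbb R^m$ such that $\Phi^*\lambda^p\ne0$ and mass does not concentrate: $\sup_{x,y}\|\Phi(x)\|(B_r(y))\to0$ as $r\to0$. Set
$$\omega_p(g)=\inf_\Phi\ \sup_{x\in X}\mathbf M(\Phi(x)).$$

**(W1)** $0<\omega_p(g)\le C(g)\,p^{(n-2)/n}$ [Gu, Theorem 1 and the appendix on Riemannian manifolds].

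**(W2)** Mass-continuous maps have no concentration of mass, and the infimum may be taken over them [LMN, Lemma 2.7 and Corollary 2.13].

**(W3)** Two continuous families of cycles over $X$ are homotopic if their uniform flat distance is less than a constant depending on $(M,g)$ and $m$ [LMN, Proposition 2.12].

The homological assumption made in [LMN] plays no role in (W2) or (W3); see also [Wu, Lemma 2.3].

**(W4)** $\lim_{p\to\infty}p^{-(n-2)/n}\omega_p(g)=a_n\operatorname{Vol}(M,g)^{2/n}$, with $a_n>0$ [Wu, Theorem 1.1].

### 2.4. Polyhedral chains

We use three standard consequences of the approximation and deformation theorems in $\mathbb R^N$ [Fl; Fe, §4.2; Wh1].

**(P1)** A compactly supported chain of finite mass is a flat limit of polyhedral chains whose masses converge to its mass. Supports and flat distances can be taken in any neighbourhood of its support.

**(P2)** If such a chain $R$ has polyhedral boundary and $\eta>0$, then some polyhedral chain has the same boundary, has mass at most $C\mathbf M(R)+\eta$, and lies within distance $\eta$ of $\operatorname{spt}R$.

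**(P3)** A polyhedral $k$-cycle $y$, $k\ge1$, with $\mathbf M(y)\le cr^k$ bounds a polyhedral chain of mass at most $Cr\mathbf M(y)$ lying within distance $Cr$ of $\operatorname{spt}y$.

Here $c$ and $C$ depend only on the dimensions.

## 3. A deformation lemma for a fixed surface

Let $S$ be a closed smooth surface, possibly disconnected or non-orientable. Suppose that each component of its orientation double cover $\widehat S$ has genus at most $\gamma$. Write $\mathcal B(S,M)=(C^0\cap W^{1,2})(S,M)$; the area is continuous on this space.

**Proposition 3.1.** *Suppose $0<a<b$ and $[a,b]\cap\Lambda_\gamma(g)=\varnothing$. Let $Z\subset S$ be finite and let $D$ be a simplex. Let $u:D\to\mathcal B(S,M)$ be continuous, with $A(u_x)<b$ on $D$ and $A(u_x)<a$ on $\partial D$. Then there is a homotopy $u^t$, $0\le t\le1$, starting at $u$ and constant on $\partial D$, such that*
$$u^t_x|_Z=u_x|_Z,\qquad A(u_x^t)<b,\qquad A(u^1_x)<a\qquad\text{for all }x,t.$$

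*Proof.* **Step 1: reduction to immersions.** In Steps 1–3 we assume that $u$ is continuous into $C^\infty(S,M)$. We construct a homotopy, continuous into $C^1(S,M)$, with all the required properties except the condition on $Z$.

Fix an embedding $e:S\to\mathbb R^5$, and let $M'=M\times\mathbb R^5/L\mathbb Z^5$. By (M2), minimal surfaces of area at most $2b$ in $M'$ have diameter bounded independently of $L\geq1$. For large $L$, the torus component of a parametrization therefore lifts to a harmonic map into $\mathbb R^5$, and is constant. Hence $[a,b]\cap\Lambda_\gamma(M')=\varnothing$.

For small $\varepsilon$, the maps $(u_x,\varepsilon e)$ are immersions into $M'$ satisfying the same strict area bounds as $u_x$. Let $\Gamma$ be their homotopy class, relative to $\partial D$, among maps $D\to\mathfrak M\cap\{A<b\}$. Define
$$\beta(s)=\inf_{\Psi\in\Gamma}\max_{x\in D}A_s(\Psi_x).$$
Projection to $M$ does not increase area, so it suffices to prove $\beta(0)<a$. Suppose instead that $\beta(0)\in[a,b)$.

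**Step 2: Struwe's monotonicity argument** [Str]. The function $\beta$ is nondecreasing, and $\beta(s)\to\beta(0)$ as $s\to0$. Let $s>0$ be a point of differentiability so small that $\beta(s)<b$ and $A_s<a$ on the boundary values. Put $\kappa=\beta'(s)+3$. We claim that, for every $\eta>0$, the set
$$\mathcal N=\{|A_s-\beta(s)|\le\eta,\ G\le\kappa+2\}$$
contains a point where $\|dA_s\|<\eta$.

Suppose not. After decreasing $\eta$, we may assume that $\mathcal N$ contains no boundary value. Take a locally Lipschitz pseudo-gradient field $V$ that vanishes outside $\mathcal N$ and satisfies $\|V\|\le1$, $dA_s[V]\le0$, and
$$dA_s[V]\le-\eta/2\quad\text{on }\{|A_s-\beta(s)|\le\eta/2,\ G\le\kappa+1\}.$$
By (V1), its flow is complete and $\|dG\|\le C$ on $\mathcal N$.

For small $h>0$, choose $\Psi\in\Gamma$ with
$$\max_D A_{s+h}(\Psi_x)\le\beta(s)+(\kappa-1)h<b.$$
Flow this family for time $1/C$. It stays in $\Gamma$, because $A\le A_s<b$ along the flow.

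A point that initially has $A_s\ge\beta(s)-h$ initially has $G\le\kappa$, and so keeps $G\le\kappa+1$. Its final value of $A_s$ is therefore at most
$$\max\{\beta(s)-\eta/2,\ \beta(s)+(\kappa-1)h-\eta/(2C)\}.$$
All other points stay below $\beta(s)-h$. For small $h$ this contradicts the definition of $\beta(s)$, and proves the claim.

**Step 3: passage to the limit.** Since $\beta'$ is integrable near zero and $1/(s\log(1/s))$ is not, there are differentiability points $s_k\to0$ with $s_k\log(1/s_k)\beta'(s_k)\to0$. The claim and the density of smooth maps give smooth immersions $\Psi_k$ with
$$A(\Psi_k)\to\beta(0),\qquad s_k\log(1/s_k)G(\Psi_k)\to0,\qquad \|dA_{s_k}(\Psi_k)\|<\tfrac12s_k^{5/4}.$$
Lift them to immersions $\widehat\Psi_k$ of $\widehat S$. Averaging a variation of $\widehat\Psi_k$ over the deck group preserves the first variation and does not increase the norm. Thus $\|dA_{s_k}(\widehat\Psi_k)\|\le2\|dA_{s_k}(\Psi_k)\|$. Applying (V2) to each component of $\widehat S$ gives $\beta(0)\in\Lambda_\gamma(M')$, a contradiction.

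**Step 4: the general case.** Mollify $u_x$, restore its values on $Z$ with fixed bump functions, and apply $\Pi$. This gives a family $\tilde u$, continuous into $C^\infty(S,M)$, that agrees with $u$ on $Z$ and is uniformly as close to $u$ in $\mathcal B$ as we wish. Linear interpolation followed by $\Pi$ joins $u$ to $\tilde u$. It preserves the values on $Z$ and the strict area bounds.

Let $w^t$ be the homotopy of $\tilde u$ given by Steps 1–3. By reparametrizing and mollifying in $t$, we may assume it is smooth in $t$. It still satisfies $w^0=\tilde u$ and $A(w_x^t)<b$, and $A(w_x^t)<a$ if $t=1$ or $x\in\partial D$.

Choose disjoint coordinate discs $B_z=\{|y|\le1\}$ centred at the points $z\in Z$. Choose a smooth family $\theta_r:S\to S$, $0\le r\le1$, fixing $Z$, with $\theta_0=\mathrm{id}$ and $\theta_r$ a diffeomorphism for $r<1$. Arrange that $\theta_1$ collapses each $B_z$ to $z$ and maps the complement of the discs diffeomorphically onto $S\setminus Z$.

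The homotopy $\tilde u_x\circ\theta_r$ preserves area and the values on $Z$. Follow it by
$$v_x^t(y)=\begin{cases}w_x^t(\theta_1(y)),&y\notin\bigcup_z B_z,\\ w_x^{t|y|}(z),&y\in B_z.\end{cases}$$
This family is continuous in $\mathcal B$, and $v_x^t(z)=u_x(z)$. On $B_z$ it has rank at most one, so $A(v_x^t)=A(w_x^t)$.

The concatenation of these three homotopies has every required property except constancy on $\partial D$. Its area is less than $a$ at all times over a neighbourhood of $\partial D$. Replace its time variable $t$ by $t\chi(x)$, where $\chi:D\to[0,1]$ vanishes on $\partial D$ and equals one outside that neighbourhood. ∎

## 4. Min-max with changing topology

### 4.1. Templates

Let $X\subset\mathbb R^m$ be a finite cubical complex. A *template over $X$* consists of a finite complex $\mathcal K$ of convex polytopes in a Euclidean space, a linear map $\pi$ from that space to $\mathbb R^m$, and a set $T$ of $(m+2)$-cells of $\mathcal K$. We require:

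**(T1)** On every cell $f$ of $\mathcal K$, the map $\pi$ has rank $\min(m,\dim f)$.

**(T2)** Every $(m+1)$-cell $f$ with $\pi(f)\cap X\ne\varnothing$ is a facet of an even number of cells of $T$.

For each $f$ in (T2), fix a pairing of those cells. Take the disjoint union of the cells of $T$, and glue each pair along the corresponding facet. We denote the resulting compact polyhedron, and the template itself, by $E$. The natural map $E\to|\mathcal K|$ is finite-to-one. We also write $\pi$ for the induced map $E\to\mathbb R^m$.

For $x\in X$, put $E_x=E\cap\pi^{-1}(x)$, and put $f_x=f\cap\pi^{-1}(x)$ for each cell $f$. Let $c\in T$. The nonempty faces of $c_x$ are the sets $f_x$, where $f$ is a face of $c$ with $x\in\pi(\operatorname{relint}f)=\operatorname{relint}\pi(f)$. By (T1), such a set has dimension $\max(\dim f-m,0)$.

If such an $f$ is a facet, then $x$ is interior to $\pi(f)$, hence to the image of every cell containing $f$. Thus $c_x$ is empty, a point, or a polygon, and each edge of a polygon is glued to exactly one other edge.

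Gluing the polygons along these pairs of edges gives a closed surface $S_x$, possibly empty. The fibre $E_x$ is obtained from $S_x$ by identifying some vertices and adding finitely many isolated points. Only finitely many topological types occur. Let $\gamma(E)$ bound the genera of the components of all their orientation covers.

Let $\mathcal S(E,\mathbb R^N)$ and $\mathcal S(E,M)$ be the sets of continuous maps that are smooth on each closed cell. Real functions of this kind provide partitions of unity subordinate to any open cover of $E$. To see this, pull back a bump function from a small Euclidean ball and restrict it to one component of the preimage of the ball.

Let $\mathcal B(E_x)$ be the Banach space of continuous maps $E_x\to\mathbb R^N$ that are $W^{1,2}$ on each polygon.

**Lemma 4.1.** *Restrictions of elements of $\mathcal S(E,\mathbb R^N)$ are dense in $\mathcal B(E_x)$.*

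*Proof.* Let $v\in\mathcal B(E_x)$. By subtracting an element of $\mathcal S(E,\mathbb R^N)$, we may assume that $v$ vanishes at the vertices and isolated points. By logarithmic cutoff, we may assume that it vanishes near them. By a partition of unity, we may then assume that it is supported near an interior point of a polygon or of an edge.

Near such a point, $E$ has a chart in $\mathbb R^m\times\mathbb R^2$ that is affine on each of the one or two cells involved, and in which $\pi$ is the first projection. This uses that $\pi$ has rank $m$ on facets. Mollify $v$ in the $\mathbb R^2$ variable and multiply by a cutoff in the $\mathbb R^m$ variable. ∎

For $F\in\mathcal S(E,M)$ and $x\in X$, define
$$a_F(x)=\sum_{c\in T}A(F|_{c_x}),\qquad \Phi_F(x)=\sum_{c\in T}F_\#[c_x],$$
where only polygons contribute. The edges cancel in pairs, so $\Phi_F(x)$ is a cycle. Its mass is at most $a_F(x)$.

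In affine coordinates $(x,z)\in\mathbb R^m\times\mathbb R^2$ on $c$, the indicator function of $c_x$ depends continuously on $x$ in $L^1(\mathbb R^2)$. In the interior of $\pi(c)$ this follows from convexity, and over the boundary of $\pi(c)$ the fibres are points. Consequently $a_F$ is continuous and $\Phi_F$ is flat-continuous. The same holds jointly for smooth homotopies of $F$.

The push-forwards of the area measures of $F|_{E_x}$ also depend continuously on $x$, and they have no atoms. Since $X$ is compact, $\Phi_F$ has no concentration of mass.

Fix $p$. Call $E$ a *$p$-template* if $\Phi_F$ is a $p$-sweepout for some $F$. In that case put
$$W_E(g)=\inf\Big\{\max_Xa_F:\ F\in\mathcal S(E,M),\ \Phi_F\text{ is a $p$-sweepout}\Big\}.$$
The class of competitors does not depend on $g$. Hence $W_E$ is continuous in $g$ and $W_E(cg)=cW_E(g)$ for constants $c>0$. Also $W_E(g)\ge\omega_p(g)>0$.

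### 4.2. The min-max theorem

**Theorem 4.2.** *For every $p$-template $E$ and every metric $g$, we have $W_E(g)\in\Lambda_{\gamma(E)}(g)$.*

*Proof.* Suppose not. By (M3), there are $0<a<W_E(g)<b$ with $[a,b]\cap\Lambda_{\gamma(E)}(g)=\varnothing$. Choose a competitor $F$ with $a_F<b$.

Triangulate $X$ so that each set $\pi(f)\cap X$, $f\in\mathcal K$, is a subcomplex. Order the simplices by nondecreasing dimension. Let $\sigma$ be a simplex and $X'$ the union of the earlier ones. Suppose that $a_F<b$ on $X$ and $a_F<a$ on $X'$. We will find a competitor with $a_F<b$ on $X$ and $a_F<a$ on $X'\cup\sigma$. By induction this contradicts $W_E(g)>a$.

*Trivialization.* Since $\partial\sigma\subset X'$, there is a smaller simplex $D\subset\operatorname{relint}\sigma$ of the same dimension with $a_F<a$ on $\sigma\setminus\operatorname{relint}D$. If $\sigma$ is a vertex, take $D=\sigma$.

The relative boundary of $\pi(f)$ is a union of images of faces of $f$. So the condition $x\in\operatorname{relint}\pi(f)$ is independent of $x\in D$. The fibres over $D$ thus have a fixed combinatorial type, and their vertices depend affinely on $x$.

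Fix one such fibre $Y$. Subdivide each polygon by coning from the centroid of its vertices. This gives homeomorphisms $h_x:Y\to E_x$ that are affine on each triangle and depend affinely on $x\in D$. For $H\in\mathcal S(E,\mathbb R^N)$, the map $x\mapsto H\circ h_x\in\mathcal B(Y)$ is continuous. Also $A(F\circ h_x)=a_F(x)$.

*Deformation over $D$.* Let $S$ be the closed surface associated with $Y$, with a smooth structure bi-Lipschitz compatible with its polygons. If $S$ is empty, there is nothing to do. Otherwise apply Proposition 3.1 to $F\circ h_x$, with $Z$ the vertex set of $S$.

The homotopy fixes the values on $Z$, so it descends to $Y$; we keep it constant at the isolated points. We obtain $u_x^t\in\mathcal B(Y)$ with values in $M$, with $A(u_x^t)<b$ and $A(u_x^1)<a$. The difference
$$w_{x,t}=u_x^t-F\circ h_x$$
vanishes if $t=0$ or $x\in\partial D$.

*Extension to $E$.* Fix $\varepsilon>0$. The set $C=\{(x,t):\|w_{x,t}\|_{\mathcal B(Y)}\ge\varepsilon\}$ is a compact subset of $\operatorname{relint}D\times(0,1]$. By Lemma 4.1 and continuity, we can cover $C$ by finitely many open sets $O_i\subset\mathbb R^m\times(0,1]$ and choose $H_i\in\mathcal S(E,\mathbb R^N)$ with
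$$\|H_i\circ h_x-w_{x,t}\|_{\mathcal B(Y)}<\varepsilon\qquad\text{for }(x,t)\in O_i,\ x\in D.$$
We take the $O_i$ to contain no point over the closed set $X'\cup(\sigma\setminus\operatorname{relint}D)$.

Choose smooth functions $\chi_i\ge0$, compactly supported in $O_i$, whose sum is at most one everywhere and equals one on $C$. Put
$$H^t(e)=\sum_i\chi_i(\pi(e),t)H_i(e).$$
Then $H^0=0$, and $H^t$ vanishes over $X'\cup(\sigma\setminus\operatorname{relint}D)$. Moreover $\|H^t\circ h_x-w_{x,t}\|_{\mathcal B(Y)}\le\varepsilon$ on $D\times[0,1]$.

For small $\varepsilon$, the maps $F^t=\Pi(F+H^t)$ are therefore defined over $\sigma$, and they satisfy $a_{F^t}<b$ and $a_{F^1}<a$ there. By compactness and continuity, $\sigma$ has a neighbourhood $U\subset\mathbb R^m$ such that all $F^t$ are defined on $\pi^{-1}(U)$ and $a_{F^t}<b$ on $U\cap X$.

Take $\chi\in C_c^\infty(U,[0,1])$ equal to one on $\sigma$. Define $F'(e)=F^{\chi(\pi(e))}(e)$ over $U$, and $F'=F$ elsewhere. This map is smoothly homotopic to $F$, so it is a competitor. Since $\chi\circ\pi$ is constant on fibres, $a_{F'}<b$ on $X$ and $a_{F'}<a$ on $X'\cup\sigma$. ∎

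## 5. Templates compute the widths

**Theorem 5.1.** *For every $p$ and $g$, we have $\omega_p(g)=\inf_EW_E(g)$, where $E$ ranges over all $p$-templates.*

### 5.1. Decomposing small cycles

We use a quantitative form of Weil's double-complex argument. Fix $r>0$. For $q\in r\mathbb Z^N$, let $B_q=q+[-r,r]^N$. For a finite set $\sigma\subset r\mathbb Z^N$, let $B_\sigma=\bigcap_{q\in\sigma}B_q$, with $B_\varnothing=\mathbb R^N$.

Let $\mathcal C_j^k$ be the group of finitely supported families $y=(y_\sigma)_{\#\sigma=j}$, where $y_\sigma$ is a polyhedral $k$-chain in $B_\sigma$. Put $|y|=\sum_\sigma\mathbf M(y_\sigma)$ and $\operatorname{spt}y=\bigcup_\sigma\operatorname{spt}y_\sigma$. Define $\delta:\mathcal C_j^k\to\mathcal C_{j-1}^k$ by
$$(\delta y)_\sigma=\sum_{q\notin\sigma}y_{\sigma\cup\{q\}},$$
with $\delta=0$ on $\mathcal C_0^k$. Then $\delta^2=0$ and $\delta\partial=\partial\delta$.

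**Lemma 5.2.** *For each $j\ge0$ there are positive constants $\eta_j,C_j$, depending on $j,N,r$, and $R_j$, depending only on $j,N$, with the following property. Suppose $k\ge1$ and $y\in\mathcal C_j^k$ satisfies $\partial y=0$, $\delta y=0$ and $|y|\le\eta_j$. Then there is $y'\in\mathcal C_{j+1}^k$, supported within distance $R_jr$ of $\operatorname{spt}y$, with*
$$\delta y'=y,\qquad\partial y'=0,\qquad|y'|\le C_j|y|.$$

*Proof.* We use induction on $j$, for all $k$ at once. We first find $Q\in\mathcal C_j^{k+1}$, supported within distance $R_jr$ of $\operatorname{spt}y$, with
$$\partial Q=y,\qquad\delta Q=0,\qquad|Q|\le C|y|.$$
For $j=0$, this is (P3). For $j\ge1$, cone off each $y_\sigma$ in the convex set $B_\sigma$ to obtain $Q_1$ with $\partial Q_1=y$. The element $\delta Q_1$ is small and is killed by both $\partial$ and $\delta$. By induction, $\delta Q_1=\delta Q_2$ with $\partial Q_2=0$, and the mass and support of $Q_2$ are controlled. Take $Q=Q_1+Q_2$.

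For $\xi\in(-r/2,r/2)^N$, the cubes $D_q=q+\xi+[-r/2,r/2)^N\subset B_q$ partition $\mathbb R^N$. Set
$$(hQ)_\sigma=\sum_{q\in\sigma}Q_{\sigma\setminus\{q\}}\llcorner D_q .$$
In $(\delta hQ+h\delta Q)_\sigma$ all terms cancel in pairs except $\sum_qQ_\sigma\llcorner D_q=Q_\sigma$. Hence $\delta hQ=Q$. The element $y'=\partial hQ$ therefore satisfies $\delta y'=y$ and $\partial y'=0$. Averaging the slicing inequality over $\xi$ gives a choice with $|y'|\le|y|+C(N)|Q|/r$. ∎

### 5.2. Proof of Theorem 5.1

Fix $\varepsilon>0$. By (W2), there is a mass-continuous $p$-sweepout $\Phi$ on some $X\subset\mathbb R^m$ with all masses at most $L=\omega_p(g)+\varepsilon$. Choose a tubular neighbourhood $U$ of $M$, of radius $\rho$, on which $|d\Pi|\le1+\varepsilon$.

Choose $r$ small in terms of $\rho,m,N$, and then choose $\eta>0$ small. The constants $C$ below do not depend on $\eta$.

Subdivide and rescale $X$ so that it is a subcomplex of the unit cubical lattice of $\mathbb R^m$, and $\mathbf M(\Phi(x)-\Phi(x'))\le\eta$ whenever $x,x'$ lie in a common cell.

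**Step 1: polyhedral cycles at the vertices.** We find polyhedral 2-cycles $P_v$, indexed by the vertices of $X$ and lying within distance $\rho/2$ of $M$. The flat distance in $U$ from $P_v$ to $\Phi(v)$ will be at most $\eta$, and
$$\mathbf M(P_v)\le L+\eta,\qquad \mathbf M(P_v-P_w)\le2\eta\quad\text{if $v,w$ lie in a common cell}.\tag{1}$$

A finite-mass mod 2 chain is given by a rectifiable set. Partition the union of the finitely many sets $\Phi(v)$ according to which of them contain a given point. Each $\Phi(v)$, and each difference $\Phi(v)-\Phi(w)$, is then a sum of disjoint pieces of this partition.

Approximate each piece once, using (P1), and form the corresponding sums $P_v'$. They satisfy the required bounds with room to spare. Also $P_v'-\Phi(v)=R_v+\partial Q_v$, with $R_v,Q_v$ near $M$ and of arbitrarily small mass. Since $\partial R_v=\partial P_v'$ is polyhedral, (P2) gives a polyhedral chain of arbitrarily small mass with this boundary. Add it to $P_v'$ to obtain $P_v$.

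**Step 2: a chain map.** Put $y(v)=P_v\in\mathcal C_0^2$. By induction on $j\ge1$, Lemma 5.2 assigns to each $j$-cell $\tau$ of $X$ an element $y(\tau)\in\mathcal C_j^2$ with
$$\partial y(\tau)=0,\qquad\delta y(\tau)=y(\partial\tau),\qquad|y(\tau)|\le C\eta.\tag{2}$$
Here $y$ is extended additively. The lemma applies because $y(\partial\tau)$ is killed by $\partial$ and $\delta$, and is small by (1) or by induction. By the choice of $r$, all supports lie within distance $3\rho/4$ of $M$.

Choose a finite 2-dimensional simplicial complex $K\subset\mathbb R^N$ in which all the $y(\tau)_\sigma$ are simplicial cycles. Let $V$ be the disjoint union of the vertices of $K$ and the finitely many points of $r\mathbb Z^N$ occurring in the index sets $\sigma$. Let $\Delta^V\subset\mathbb R^V$ be the standard simplex, and regard $K$ also as a subcomplex of it. Let $\iota:\mathbb R^V\to\mathbb R^N$ be the linear map sending each vertex to its position in $\mathbb R^N$.

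For a $j$-cell $\tau$ of $X$, define a simplicial $(j+2)$-chain of $\Delta^V$ by
$$P(\tau)=\sum_{\#\sigma=j}\ \sum_{\Delta\in y(\tau)_\sigma}\sigma*\Delta .$$
The inner sum runs over triangles, and $*$ denotes the join. Each $y(\tau)_\sigma$ is a cycle, so the faces obtained by deleting a vertex of $\Delta$ cancel. Thus (2) gives
$$\partial P(\tau)=P(\partial\tau).\tag{3}$$
Since $\Delta\subset B_\sigma$ and $r$ is small, $\iota$ maps each of these simplices into $U$.

**Step 3: the template.** A lattice cell $\tau$ with centre $z$ and set of directions $J\subset\{1,\dots,m\}$ has the dual cube
$$\tau^*=\{x':x_i'=z_i\text{ for }i\in J,\ \ |x_i'-z_i|\le\tfrac12\text{ for }i\notin J\}.$$
Checking one coordinate at a time gives the following fact.

$(*)$ If $\operatorname{dist}_\infty(x,\tau^*)<\frac12$, then $\tau$ is a face of the smallest lattice cell containing $x$.

Let $\mathcal K$ be the product of $\Delta^V$ with the complex formed by the cubes $\tau^*$, $\tau\subset X$, and their faces. Let $T$ consist of the cells $\tau^*\times\zeta$, where $\tau\subset X$ and $\zeta$ is a simplex of $P(\tau)$. These have dimension $m+2$. Put
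$$\pi(x',y)=x'+\psi(y),$$
where $\psi:\mathbb R^V\to\mathbb R^m$ is a linear map, chosen below, with $|\psi|_\infty<\frac12$ on $\Delta^V$.

The boundary of $\tau^*$ is the sum of the cubes $(\tau')^*$ over the lattice cells $\tau'$ having $\tau$ as a facet. By (3), all terms of $\partial\sum_{\tau\subset X}\tau^*\times P(\tau)$ therefore cancel, except those over cubes $(\tau')^*$ with $\tau'\not\subset X$. By $(*)$, the images of the remaining terms under $\pi$ miss $X$. This proves (T2).

Write $\psi_J$ for the components of $\psi$ indexed by $J$. First choose a map $\psi^0$ with $|\psi^0|_\infty<\frac12$ on $\Delta^V$ that vanishes at the vertices of $K$ and is generic at the other vertices. Then the vectors $\psi_J^0(q)$, $q\in\sigma$, are linearly independent whenever $\#\sigma=\#J$.

On a simplex $\zeta=\sigma*\Delta$ with $\#\sigma=\#J$, the value of $\psi_J^0$ thus determines the barycentric coordinates of the vertices in $\sigma$. So $\iota$ maps each nonempty level set to a homothetic copy of $\Delta$, with ratio at most one. For all $\psi$ close enough to $\psi^0$, it follows that
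$$A\big(\iota|_{\zeta\cap\psi_J^{-1}(\xi)}\big)\le2\,\mathcal H^2(\Delta)\qquad\text{for all }\xi\in\mathbb R^J.\tag{4}$$
Indeed, as $\psi\to\psi^0$, any Hausdorff limit of level sets lies in a level set of $\psi_J^0$, and area is continuous on compact convex sets of dimension at most two.

Choose such a $\psi$ generically, so that every $\psi_J$ has maximal rank on every face of $\Delta^V$. The rank of $\pi$ on a cell $\tau^*\times\zeta$ of $\mathcal K$ is $m-\#J+\operatorname{rank}(\psi_J|_\zeta)$, so (T1) holds. Choose any pairings. This defines a template $E$, together with a map
$$F(x',y)=\Pi(\iota(y)),\qquad F\in\mathcal S(E,M).$$

**Step 4: the area estimate.** Fix $x\in X$, and let $v_0$ be a vertex of the smallest cell containing $x$. By $(*)$, only faces $\tau$ of this cell contribute to $E_x$. There are at most $3^m$ of them.

Suppose $\dim\tau\ge1$. The fibre of $\tau^*\times\zeta$ projects injectively into a level set of $\psi_J|_\zeta$. By (2) and (4), these terms have total area at most $C\eta$.

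Before applying $\Pi$, a vertex $v$ contributes $P_v\llcorner\Omega_v$, where
$$\Omega_v=\{y\in|K|:x-\psi(y)\in v^*\}.$$
These sets cover $|K|$, by $(*)$. They overlap only in null sets, because each component of $\psi$ is nonconstant on each triangle. By (1), the vertex terms therefore have total area at most $\mathbf M(P_{v_0})+C\eta$, and their sum differs from $P_{v_0}$ by mass at most $C\eta$. Hence
$$a_F(x)\le(1+\varepsilon)^2(L+C\eta),\qquad \mathbf M\big(\Phi_F(x)-\Pi_\#P_{v_0}\big)\le C\eta .$$

In particular, the flat distance from $\Phi_F(x)$ to $\Phi(x)$ is at most $C\eta$. For small $\eta$, (W3) shows that $\Phi_F$ is a $p$-sweepout. Thus $E$ is a $p$-template and
$$W_E(g)\le(1+\varepsilon)^2(\omega_p(g)+\varepsilon+C\eta).$$
Let $\eta\to0$ and then $\varepsilon\to0$. The reverse inequality was noted in §4.1. ∎

Theorems 4.2 and 5.1, together with (M1), prove **Theorem C**. Since $\omega_1(g)>0$, every $(M,g)$ contains a minimal surface.

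## 6. Proof of Theorem A

The next lemma uses the Lusternik–Schnirelmann argument of Gromov and Guth [Gu]. Liokumovich and Staffa [LS] used an argument of this kind to prove generic density of geodesic nets without a Weyl law.

**Lemma 6.1.** *Let $g'=e^\varphi g$, where $\varphi\ge0$ is smooth and not identically zero. There is $\delta>0$ such that $\omega_{p+1}(g')\ge\omega_p(g)+\delta$ for all $p\ge1$.*

*Proof.* Choose $\eta>0$ and a small $g$-geodesic ball $B_R$ on which $g'\ge(1+\eta)^2g$. We may assume that $g=dr^2+g_r$ in polar coordinates, with $g_r$ increasing in $r$. Put $\rho=\eta R/(1+\eta)$.

Let $f:M\to M$ be the identity outside $B_R$ and the radial map $r\mapsto(1+\eta)(r-\rho)_+$ inside. It is Lipschitz homotopic to the identity, it is constant on $B_\rho$, and $f^*g\le g'$. Thus every cycle $P$ satisfies
$$\mathbf M_g(f_\#P)\le\mathbf M_{g'}(P)-\|P\|_{g'}(B_\rho).$$

Let $q:(M,g')\to S^n$ be a collapse defining $\lambda$ that is constant outside $B_\rho$. Choose $\delta>0$ with $2\delta\operatorname{Lip}(q)^2<\omega_1(S^n)$.

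Let $\Phi$ be a mass-continuous $(p+1)$-sweepout. After subdivision, its domain is a union of subcomplexes $X_1$ and $X_2$, where $\|\Phi(x)\|_{g'}(B_\rho)$ is at most $2\delta$ on $X_1$ and at least $\delta$ on $X_2$.

The family $q_\#\Phi|_{X_1}$ has too little mass to be a 1-sweepout, so $\Phi^*\lambda$ vanishes on $X_1$. If $\Phi^*\lambda^p$ vanished on $X_2$, the relative cup product would give $\Phi^*\lambda^{p+1}=0$. Hence $f_\#\Phi|_{X_2}$ is a $p$-sweepout, and
$$\omega_p(g)\le\sup_x\mathbf M_{g'}(\Phi(x))-\delta.$$
Now apply (W2). ∎

*Proof of Theorem A.* Suppose that $\Sigma_1,\dots,\Sigma_k$ are the only minimal surfaces. By (M1), every $\Lambda_\gamma(g)$ lies in the closed discrete set
$$\Lambda=\Big\{\tfrac12\sum_im_i\mathcal H^2(\Sigma_i):m_i\in\mathbb Z_{\ge0}\Big\}.$$
By Theorem 4.2, the infimum in Theorem 5.1 is therefore attained, and $\omega_p(g)\in\Lambda$ for all $p$.

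Choose a smooth nonzero $\varphi\ge0$ whose support misses all the $\Sigma_i$, and put $g_t=e^{t\varphi}g$. Fix $p$ and a $(p+1)$-template $E$ with $W_E(g)=\omega_{p+1}(g)$.

By (M2) and (M3), for small $t$ every $\mu\in\mathcal M_{\gamma(E)}(g_t)$ of mass at most $2W_E(g)+1$ has support disjoint from $\operatorname{spt}\varphi$. Such a measure belongs to $\mathcal M_{\gamma(E)}(g)$. Thus $W_E(g_t)\in\Lambda$ for small $t$, and continuity gives $W_E(g_t)=W_E(g)$. For one such $t>0$, Lemma 6.1 yields
$$\omega_p(g)<\omega_{p+1}(g_t)\le W_E(g_t)=\omega_{p+1}(g).$$

So the widths form a strictly increasing sequence in $\Lambda$. If all the area ratios were rational, in particular if $k=1$, then $\Lambda\subset c\mathbb Z$ for some $c>0$. This would give $\omega_p(g)\ge cp$, contradicting (W1). ∎

## 7. Proof of Theorem B

As in [IMN, MNS], we study how the widths change under conformal deformations. Our critical points may be branched or multiply covered, and hence degenerate. We replace nondegeneracy by a variant of the Morse–Sard argument.

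**Lemma 7.1.** *Let $t,f,b$ be smooth functions on a finite-dimensional manifold $Y$, with $b<0$. Let $Q\subset Y$ be a set at whose points $df=b\,dt$. Suppose that*
$$(f(x)-f(y))(t(x)-t(y))\ge0\qquad\text{for all }x,y\in Q.$$
*Then $f(Q)$ has measure zero.*

*Proof.* We use induction on $k=\dim Y$; the case $k=0$ is clear. Put $\alpha=df-b\,dt$. The points where $\alpha$ vanishes to finite order lie in countably many smooth hypersurfaces, namely regular zero sets of derivatives of its coefficients. The induction hypothesis applies to these hypersurfaces. Points of $Q$ where $dt=0$ are critical points of $f$, and Sard's theorem applies to them.

Cover the remaining points by countably many compact coordinate cubes in which $t$ is a coordinate. Let $x,y\in Q$ be points of one cube at which $\alpha$ vanishes to infinite order. Integration along the segment joining them gives
$$f(y)-f(x)-\bar b\,(t(y)-t(x))=O(|x-y|^{k+1}),$$
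where $\bar b<0$ is the average of $b$ on the segment. The terms $f(y)-f(x)$ and $-\bar b(t(y)-t(x))$ have nonnegative product. Hence $|f(y)-f(x)|\le C|x-y|^{k+1}$.

Divide the cube into $\ell^k$ equal cubes. The image under $f$ of the points in question has outer measure $O(\ell^{-1})$. Let $\ell\to\infty$. ∎

**Proposition 7.2.** *Let $\varphi\in C^\infty(M)$ and $g_t=e^{t\varphi}g$. Suppose that, for a dense set of $t\in[0,t_1]$, every minimal surface $\Sigma$ of $g_t$ satisfies $\int_\Sigma\varphi\,d\mathcal H^2_{g_t}\le0$. Then $\omega_p(g_{t_1})\le\omega_p(g)$ for every $p$.*

*Proof.* Fix a $p$-template $E$. By Theorem 5.1, it suffices to prove $W_E(g_{t_1})\le W_E(g)$.

For $t$ in the dense set, Theorem 4.2 and (M1) give $\mu_t\in\mathcal M_{\gamma(E)}(g_t)$ with
$$\mu_t(M)=2W_E(g_t)>0,\qquad\int\varphi\,d\mu_t\le0.$$
By (M3) and continuity of $W_E$, such a measure exists for every $t\in[0,t_1]$. Replacing $\varphi$ by $\varphi-\varepsilon$ only multiplies $g_t$, $\mu_t$ and $W_E(g_t)$ by $e^{-\varepsilon t}$. Since we can let $\varepsilon\to0$ at the end, we may assume that $\int\varphi\,d\mu_t<0$ for all $t$.

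Let $S$ be a closed oriented surface, possibly disconnected. Teichmüller theory provides a smooth finite-dimensional family of metrics $h_\tau$ on $S$ representing all conformal classes up to diffeomorphism. Consider the smooth function
$$\mathcal D(t,\tau,u)=\tfrac12\int_Se^{t\varphi(u)}|du|^2_{h_\tau,g}\,d\mathrm{vol}_{h_\tau},\qquad u\in C^{2,1/2}(S,M).$$
Call $(t,\tau,u)$ a *solution* if $u:(S,h_\tau)\to(M,g_t)$ is weakly conformal and harmonic. At a solution, the derivatives of $\mathcal D$ in $\tau$ and $u$ vanish, and
$$\mathcal D=\mu_u(M),\qquad\partial_t\mathcal D=\int\varphi\,d\mu_u.$$

In a local trivialization, the tension field is a smooth map of $(t,\tau,u)$ into $C^{0,1/2}$. Its derivative at a solution is Fredholm, by ellipticity. Compose the tension field with a projection onto the range of this derivative and apply the implicit function theorem. This shows that all nearby solutions lie in a finite-dimensional smooth submanifold.

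Solutions are smooth, so they form a separable metric space. There are countably many topological types of $S$. Thus countably many finite-dimensional manifolds $Y_i$ contain all solutions.

Put $W(t)=2W_E(g_t)$, and suppose $W(t_1)>W(0)$. For $c\in(W(0),W(t_1))$, let $t_c$ be the first time at which $W=c$. Then $t_c$ is increasing in $c$. Represent $\mu_{t_c}$ by a solution $x_c$, so that $\mathcal D(x_c)=c$ and $\partial_t\mathcal D(x_c)<0$.

Apply Lemma 7.1 on $Y_i\cap\{\partial_t\mathcal D<0\}$, with $f=\mathcal D$, $b=\partial_t\mathcal D$, and $Q$ the set of those $x_c$ that lie in $Y_i$. It follows that the interval $(W(0),W(t_1))$ is a countable union of null sets, a contradiction. ∎

**Corollary 7.3 (closing lemma).** *Let $g$ be any metric, and let $\varphi\in C^\infty(M)$ satisfy $\int\varphi\,d\mathrm{vol}_g>0$. For every $t_1>0$ there is a nonempty open interval of $t\in(0,t_1)$ for which $e^{t\varphi}g$ has a minimal surface $\Sigma$ with $\int_\Sigma\varphi>0$. If $\varphi\ge0$, the proof does not use* (W4).

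*Proof.* Otherwise Proposition 7.2 gives $\omega_p(g_{t_1})\le\omega_p(g)$ for all $p$.

If $\varphi\ge0$, Lemma 6.1 then gives $\omega_{p+1}(g)\ge\omega_p(g)+\delta$ for all $p$, contradicting (W1).

In general, $t\mapsto\operatorname{Vol}(M,g_t)=\int e^{nt\varphi/2}\,d\mathrm{vol}_g$ is convex and has positive derivative at zero. So $\operatorname{Vol}(M,g_{t_1})>\operatorname{Vol}(M,g)$, contradicting (W4). ∎

*Proof of Theorem B.* Let $\mathcal G$ be the space of all smooth metrics, or one conformal class, with the $C^\infty$ topology. It is a Baire space. For $\varphi\in C^\infty(M)$, let $\mathcal G_\varphi$ be the set of $g\in\mathcal G$ such that
$$\int_M\varphi\,d\mathrm{vol}_g>0\quad\text{and}\quad\int_\Sigma\varphi\le0\ \text{ for every minimal surface $\Sigma$ of $g$}.$$
We claim that $\mathcal G_\varphi$ is nowhere dense.

For each integer $k\ge1$, the set of metrics admitting $\mu\in\mathcal M_k(g)$ with $\mu(M)\le k$ and $\int\varphi\,d\mu\ge1/k$ is closed, by (M3). Hence $\mathcal G_\varphi$ is a $G_\delta$ set.

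Suppose it is dense in a nonempty open set $O$. Choose a nonempty open set $O'$ and $t_1>0$ such that $e^{t\varphi}O'\subset O$ for $0\le t\le t_1$. By Baire's theorem, some $g\in O'$ satisfies $e^{t\varphi}g\in\mathcal G_\varphi$ for every rational $t\in[0,t_1]$. This contradicts Corollary 7.3 and proves the claim.

*Density.* Take countably many smooth nonzero functions $\varphi\ge0$ such that every nonempty open subset of $M$ contains the support of one of them. A metric outside all the corresponding sets $\mathcal G_\varphi$ has a minimal surface meeting each nonempty open set. This proves (1).

*Equidistribution.* Take a countable set of smooth functions $\varphi$ that is dense in $C^0(M)$, and let $g$ lie outside all the corresponding sets $\mathcal G_\varphi$. Let $\nu$ be the normalized volume measure, and let $\nu_\Sigma$ be the normalized area measure of $\Sigma$.

Then $\nu$ lies in the weakly closed convex hull of the $\nu_\Sigma$. Otherwise, the Hahn–Banach theorem gives, after adding a constant, a continuous $\varphi$ and $\varepsilon>0$ with $\int\varphi\,d\nu>\varepsilon$ and $\int\varphi\,d\nu_\Sigma<-\varepsilon$ for all $\Sigma$. Approximating $\varphi$ from our countable set contradicts the choice of $g$.

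Any finite convex combination of the $\nu_\Sigma$ can be approximated by a normalized sum of the measures $\mathcal H^2\llcorner\Sigma$ with nonnegative integer coefficients. So there are finite lists $L_k$ of minimal surfaces, of total area $\ell_k$, whose normalized total measures converge to $\nu$.

Concatenate these lists, repeating $L_k$ a number $N_k$ of times, where $N_k\ell_k\ge k(1+\ell_{k+1})$. An initial segment of the resulting sequence consists of complete lists and at most one incomplete list. The normalized sum over the complete lists tends to $\nu$, and the incomplete list carries a fraction of the area that tends to zero. This proves (2). ∎
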